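\documentclass[letter,twocolumn]{jpsj3}
\usepackage{amsmath}
\newcommand{\cD}{{\cal D}}
\newcommand{\cL}{{\cal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\str}{\mathop{\rm str}\nolimits}

\title{Exact Conservation of Fermion Pairs in a One-Dimensional Optical Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\inst{}

\abst{
We study the stability of repulsively bound pairs in the one-dimensional Hubbard model with hopping $J$ and interaction $U$. Existing rigorous results give an approximately conserved pair number, for strong repulsion and for times roughly exponential in $U/J$. We prove that on a ring the conservation law is exact for every $U>0$. The pair number is a winding number of Shastry's transfer matrix. It has integer eigenvalues, and its local terms decay exponentially in operator norm, uniformly in the system size. Its strong-coupling series converges, and a quasi-local unitary transformation turns the Hamiltonian into one that conserves double occupancy exactly. For the state $0,2,0,2,\ldots$ released from a superlattice, the conserved fraction of pairs is $\frac12[1+U/(U^2+16J^2)^{1/2}]$, and the time-averaged double occupancy per unit cell is $1-8J^2/U^2+O(J^3/U^3)$ at arbitrarily late times.
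}

\kword{optical lattice, Hubbard model, quantum dynamics, doublon, prethermalization, Yang--Baxter equation}

\begin{document}
\maketitle

Ultracold atoms in an optical lattice can be bound by repulsion, because an isolated lattice cannot easily absorb their interaction energy. Such pairs have been observed for bosons \cite{Win}. For fermions in three dimensions, their lifetime grows exponentially with the ratio of the interaction $U$ to the hopping $J$ \cite{Str}. Yamamoto, Yamashita and Kawakami \cite{Yam} simulated a chain of fermions after the sudden removal of a superlattice. Starting from the configuration $0,2,0,2,\ldots$, they found that the double occupancy per unit cell stays near $0.9$ at $U=9J$, that the pairs move by co-tunneling, and that local spin moments remain small. Later simulations \cite{Ens,Bau} reached longer times, but cannot decide whether the pairs eventually decay.

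Several theoretical approaches bear on this question. The strong-coupling expansion \cite{Mac} produces a dressed pair number order by order in $J/U$. Abanin, De Roeck, Ho and Huveneers \cite{Aba} proved that, for $U\gg J$, a truncated version is nearly conserved up to times almost exponential in $U/J$. The refinements known to us also give finite times \cite{Rev}, and the expansion is expected to diverge in generic models. A link between this construction and integrability was suggested in ref.~\citen{Els}. In the Bethe ansatz, pairs appear as $k$-$\Lambda$ strings \cite{Tak}, which underlie the solution of certain quenches \cite{Ryl}; this description relies on the string hypothesis. Carmelo and co-workers \cite{Car} have proposed a hidden U(1) symmetry that counts ``rotated'' electrons. On a finite lattice, such an integer label can be attached to the eigenstates by following them from $U=\infty$. It constrains the local dynamics of a large system only if it is local, and we know of no earlier locality bound that is uniform in the size.

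In this paper, we prove that the Hubbard ring has an exactly conserved, quasi-local, integer-valued pair number for every $U>0$. We first show that the Yang--Baxter equation makes the transfer matrix nearly unitary in operator norm. We then obtain the pair number as a winding number, and apply it to the quench of ref.~\citen{Yam}.

We consider a ring of $L$ sites without a confining potential,
\begin{equation}
H=-JK+UD,\qquad D=\sum_j n_{j\uparrow}n_{j\downarrow},
\end{equation}
where $K=\sum_jK_{j,j+1}$ and $K_{ij}=\sum_\sigma(c^\dagger_{i\sigma}c_{j\sigma}+{\rm H.c.})$. We set $\hbar=1$ and $\eps=J/U$. Let $s_j$ be the projector on single occupancy of site $j$, and let $\Gamma_j=1-2s_j$ be the parity of that site. Then $S=\sum_js_j=N-2D$, where $N=N_\uparrow+N_\downarrow$ is the particle number.

We call an operator \emph{quasi-local} if it has the form
\begin{equation}
A=\sum_{j=1}^L\sum_{n=1}^LA_{j,n},\qquad \|A_{j,n}\|\le C\kappa^n .
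\end{equation}
Here $A_{j,n}$ is even in the fermions and acts on the $n$ consecutive sites ending at $j$, and $C$ and $\kappa<1$ do not depend on $L$. All norms and error terms refer to the operator norm.

Fix $\eps_0>0$, as large as desired. We prove the following for $|\eps|\le\eps_0$ and $L\ge L_0$. All constants, including $L_0$, depend only on $\eps_0$.

(i) There is a quasi-local Hermitian operator $\cD(\eps)$ with integer eigenvalues such that
\begin{equation}
[\cD,H]=[\cD,N_\sigma]=0,\qquad \cD(0)=D .
\end{equation}
It extends analytically, and remains quasi-local, in a complex neighborhood of $[-\eps_0,\eps_0]$ that is independent of $L$.

(ii) There is a unitary $W(\eps)$, generated by a quasi-local operator, such that $\cD=WDW^\dagger$. The operator $W^\dagger HW/U$ is quasi-local and commutes with $D$.

(iii) For every initial state and every time $t$,
\begin{equation}
\Bigl|\sqrt{\langle D\rangle_t/L}-\sqrt{\langle D\rangle_0/L}\Bigr|\le C|\eps| .
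\label{eq:all}
\end{equation}

Energy conservation alone gives only $\langle D\rangle_t-\langle D\rangle_0=O(L\eps)$, which would allow pairs of density below $\eps$ to disappear. By eq.~(\ref{eq:all}), pairs of any density much larger than $\eps^2$ survive forever, whatever the state of the surrounding atoms.

Our tool is Shastry's Lax operator \cite{Sha} in fermionic form \cite{Olm}. We derive its exchange relation, following Shastry's argument, in order to fix the conventions. Let $a$ be an auxiliary site, which we call the carrier, and let $P_{aj}$ be the fermionic swap of $a$ and $j$. Define
\begin{align}
B_{aj}(\mu)&=e^{-i\varphi K_{aj}},\qquad \varphi=\int_0^\mu\frac{d\mu'}{\cosh\mu'},\\
G_{aj}(z)&=B_{aj}(\mu)\,e^{-izs_a},\qquad \sinh2\mu=4\eps\sin z,\label{eq:curve}
\end{align}
and $\cL_{aj}=P_{aj}G_{aj}$. Choose $y_1>0$ with $2\eps_0\sinh2y_1<1$, and let $z$ lie in the strip $|{\rm Im}\,z|\le y_1$. There $4\eps\sin z$ avoids the cuts $\pm i[1,\infty)$. Hence the principal branch of $\mu(z)$ is analytic, and $|{\rm Im}\,\mu|<\pi/4$. Using $\Gamma_aB_{aj}(\mu)\Gamma_a=B_{aj}(-\mu)$, we have
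\begin{align}
&\cL_{aj}(0)=P_{aj},\qquad \cL_{aj}(z)^\dagger=\cL_{aj}(\bar z)^{-1},\label{eq:reg}\\
&\cL_{aj}(z+\pi)=\Gamma_j\cL_{aj}(z).\label{eq:per}
\end{align}

The operator $B$ is the second quantization of a $2\times2$ matrix with diagonal entries $1/\cosh\mu$ and off-diagonal entries $-i\tanh\mu$. Multiplication of $3\times3$ matrices gives
\begin{align}
&B_{12}(\nu)B_{23}(\mu)B_{12}(\mu-\nu)\nonumber\\
&\qquad=B_{23}(\mu-\nu)B_{12}(\mu)B_{23}(\nu).\label{eq:y1}
\end{align}
Replace $\nu$ by $-\nu$, write $B(-\nu)$ as a conjugate of $B(\nu)$ by $\Gamma_1$ on the left side and by $\Gamma_3$ on the right side, and use that $\Gamma_1\Gamma_2\Gamma_3$ commutes with every factor. This gives
\begin{align}
&B_{12}(\nu)B_{23}(\mu)\Gamma_2B_{12}(\mu+\nu)\nonumber\\
&\qquad=B_{23}(\mu+\nu)\Gamma_2B_{12}(\mu)B_{23}(\nu).\label{eq:y2}
\end{align}
Now let $\mu=\mu(z)$ and $\nu=\mu(w)$, and set
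\begin{align}
R_{12}(z,w)&=\alpha B_{12}(\mu-\nu)+\beta B_{12}(\mu+\nu)\Gamma_1,\\
\alpha&=\cos\tfrac{z-w}{2}\,\cosh(\mu-\nu),\nonumber\\
\beta&=i\sin\tfrac{z-w}{2}\,\cosh(\mu+\nu).\nonumber
\end{align}
This operator satisfies
\begin{align}
&e^{-i(ws_1+zs_2)}R_{12}\,e^{i(zs_1+ws_2)}\nonumber\\
&\qquad=\alpha B_{12}(\mu-\nu)+\beta\Gamma_2B_{12}(\mu+\nu).\label{eq:y3}
\end{align}
To check this, treat the two values of $\Gamma_1\Gamma_2$ separately. For $\Gamma_1\Gamma_2=-1$ we have $B=(1-iK_{12}\sinh\mu)/\cosh\mu$, and eq.~(\ref{eq:y3}) holds identically. For $\Gamma_1\Gamma_2=1$, the terms commuting with $\Gamma_1$ agree. The part of $B$ that anticommutes with $\Gamma_1$ is $-iK_{12}\sinh\mu/\cosh^2\mu$, so the remaining terms agree if
\[
(\sin z-\sin w)\tanh(\mu+\nu)=(\sin z+\sin w)\tanh(\mu-\nu).
\]
This follows from eq.~(\ref{eq:curve}).

Equations (\ref{eq:y1}), (\ref{eq:y2}) and (\ref{eq:y3}) combine into
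\[
G_{12}(w)G_{23}(z)R_{12}=R_{23}G_{12}(z)G_{23}(w).
\]
We insert $G=P\cL$, move the swaps to the left, and iterate along $n$ distinct sites. For two carriers $a,b$ and $T_a=\cL_{an}\cdots\cL_{a1}$, the result is
\begin{equation}
R_{ab}(z,w)\,T_a(z)T_b(w)=T_a(w)T_b(z)\,R_{ab}(z,w).
\label{eq:rtt}
\end{equation}

First, we prove the estimate on which everything else rests: the carrier loses its memory exponentially fast. In the terminology of ref.~\citen{Kre}, it defines a forgetful channel. Let $E_a$ be the normalized partial trace over the carrier, that is, the trace-preserving conditional expectation onto the other modes. Let $X$ be any operator that does not involve the $n$ sites of $T_a$, and put
\begin{equation}
f_n(z)=(1-E_a)\bigl[T_a(z)^{-1}XT_a(z)\bigr].
\end{equation}
We claim that, for real $|\theta|\le\pi/2$,
\begin{equation}
\|f_n(\theta)\|\le C\rho^n\|X\|,\qquad \rho=\tanh\frac{\pi^2}{8y_1}<1 .
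\label{eq:forget}
\end{equation}

The proof begins with the positivity of $R(z,\bar z)$. Write $z=x+iy$ and $\mu=\mu_1+i\mu_2$. Then $\alpha=\cosh y\cos2\mu_2>0$ and $\beta=-\sinh y\cosh2\mu_1$. The operator $B_0=B_{12}(2i\mu_2)$ is the exponential of a real multiple of $K_{12}$, so it is positive. The operator $\Theta=B_{12}(2\mu_1)\Gamma_1$ is a Hermitian involution that anticommutes with $K_{12}$. Therefore
\begin{equation}
R(z,\bar z)=B_0^{1/2}(\alpha+\beta\Theta)B_0^{1/2}.
\end{equation}
The real and imaginary parts of eq.~(\ref{eq:curve}) are
\begin{align*}
\sinh2\mu_1\cos2\mu_2&=4\eps\sin x\cosh y,\\
\cosh2\mu_1\sin2\mu_2&=4\eps\cos x\sinh y .
\end{align*}
Eliminating $x$ gives
\begin{equation}
\alpha^2-\beta^2=1-4\eps^2\sinh^22y+\sinh^22\mu_1\sin^22\mu_2>0 .
\end{equation}
Thus $R=R(z,\bar z)$ is positive definite throughout the strip. By periodicity in $x$ and compactness, $\|R\|\|R^{-1}\|\le C$.

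Let ${\cal T}=T_a(z)T_b(\bar z)$. Equation (\ref{eq:reg}) gives ${\cal T}^\dagger=[T_a(\bar z)T_b(z)]^{-1}$, so eq.~(\ref{eq:rtt}) becomes
\begin{equation}
{\cal T}^\dagger R\,{\cal T}=R .
\end{equation}
Hence $R^{1/2}{\cal T}R^{-1/2}$ is unitary, and $\|{\cal T}\|\|{\cal T}^{-1}\|\le C$ for every $n$. An operator $X$ that involves neither $a$ nor the $n$ sites commutes with $T_a$, so that
\[
T_b(\bar z)^{-1}XT_b(\bar z)={\cal T}^{-1}X{\cal T}.
\]
The carrier $a$ is only a device here. After renaming $b$ as $a$, we conclude that $\|f_n(z)\|\le C\|X\|$ in the whole strip, uniformly in $n$.

Moreover, $f_n$ has a zero of order at least $n$ at $z=0$. Indeed, an operator that involves neither $a$ nor a new site $j$ commutes with $\cL_{aj}$. Adding this site therefore gives
\[
f_{n+1}=(1-E_a)\bigl[\cL_{aj}^{-1}f_n\cL_{aj}\bigr].
\]
At $z=0$, conjugation by $\cL_{aj}=P_{aj}$ turns any operator not involving $j$ into one not involving $a$, which $1-E_a$ annihilates. Each site thus adds one order of vanishing. The function $\tanh(\pi z/4y_1)$ maps the strip conformally onto the unit disk. The Schwarz lemma gives $\|f_n(z)\|\le C\|X\|\,|\tanh(\pi z/4y_1)|^n$, which proves eq.~(\ref{eq:forget}).

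We next construct the pair number. Let $\str_aX=4E_a(\Gamma_aX)$ be the supertrace over the carrier. It satisfies $\str_aP_{aj}=1$, and it is cyclic for even operators that have only the carrier in common. The transfer matrix of the ring is
\begin{equation}
\tau(z)=\str_a\cL_{aL}(z)\cdots\cL_{a1}(z).
\end{equation}
It commutes with $N_\sigma$. Since $R(z,z)=1$, eq.~(\ref{eq:rtt}) gives $[\tau(z),\tau(w)]=0$ for $w$ near $z$, and then in the whole strip by analyticity.

For real $|\theta|\le\pi/2$, we use $T_b=P_{ab}T_aP_{ab}$ to write
\[
\tau^\dagger\tau=\str_b\str_a\bigl[(T_a^\dagger P_{ab}T_a)P_{ab}\bigr].
\]
By eq.~(\ref{eq:forget}), we may replace $T_a^\dagger P_{ab}T_a$ by $X'=E_a(T_a^\dagger P_{ab}T_a)$, with an error $O(\rho^L)$. Now $\str_a(X'P_{ab})=X'$ and $\str_bX'=E_a(T_a^\dagger T_a)=1$. Hence
\begin{equation}
\tau(\theta)^\dagger\tau(\theta)=1+O(\rho^L),
\label{eq:unit}
\end{equation}
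and $\tau(\theta)$ is invertible for $L\ge L_0$. Inversion relations of this type are the basis of the quasi-local charges of the Heisenberg chain \cite{Ili}, whose locality is measured in the Hilbert--Schmidt norm. We need the operator norm because our statements concern every state.

To differentiate $\tau$, introduce the Hermitian operator
\begin{equation}
h_{aj}=i\cL_{aj}^{-1}\partial_\theta\cL_{aj}
=s_a+(\partial_\theta\varphi)\,e^{i\theta s_a}K_{aj}e^{-i\theta s_a}.
\label{eq:h}
\end{equation}
Let $T^{(n)}=\cL_{a,j-1}\cdots\cL_{a,j-n}$ and
\begin{equation}
q_j^{(n)}=E_a\bigl[(T^{(n)})^{-1}h_{aj}T^{(n)}\bigr],\qquad q_j=q_j^{(L-1)} .
\end{equation}
The operator $q_j^{(n)}$ acts on the sites $j-n,\ldots,j$. With $X=h_{aj}$, the difference $q_j^{(n+1)}-q_j^{(n)}$ equals $E_a[\cL^{-1}f_n\cL]$, whose norm is $O(\rho^n)$. Thus $\sum_jq_j$ is Hermitian and quasi-local. By cyclicity, $i\partial_\theta\tau=\sum_j\str_a[\cL_{aj}h_{aj}T^{(L-1)}]$. Equation (\ref{eq:forget}) gives $h_{aj}T^{(L-1)}=T^{(L-1)}q_j+O(\rho^L)$, and so
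\begin{equation}
i\tau^{-1}\partial_\theta\tau=\sum_jq_j(\theta)+O(L\rho^L).
\label{eq:gen}
\end{equation}
At $\theta=0$ the error vanishes, and $q_j=s_{j-1}+2\eps K_{j-1,j}$. The right side is then $N-2H/U$. It follows that $H$ commutes with every $\tau(\theta)$.

We now define
\begin{equation}
\cD_0=\frac N2-\frac{i}{2\pi}\int_{-\pi/2}^{\pi/2}\tau^{-1}\partial_\theta\tau\,d\theta .
\label{eq:D0}
\end{equation}
This operator commutes with $H$ and $N_\sigma$. Since the transfer matrices commute, integration gives
\[
\tau(\pi/2)=\tau(-\pi/2)\,e^{-i\pi(N-2\cD_0)}.
\]
On the other hand, eq.~(\ref{eq:per}) gives $\tau(\pi/2)=(-1)^N\tau(-\pi/2)$. Therefore
\begin{equation}
e^{2\pi i\cD_0}=1 ,
\end{equation}
so $\cD_0$ is diagonalizable with integer eigenvalues. By eq.~(\ref{eq:gen}), it differs by $O(L\rho^L)$ from the Hermitian quasi-local operator
\begin{equation}
\cD_{\rm loc}=\frac N2-\frac1{2\pi}\sum_j\int_{-\pi/2}^{\pi/2}q_j\,d\theta .
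\label{eq:Dloc}
\end{equation}
At $\eps=0$ the error vanishes and $q_j=s_{j-1}$, so that $\cD_0=D$.

Exact Hermiticity is obtained by Weyl's averaging argument. Put $V(\vartheta)=e^{i\vartheta\cD_0}$ and
\begin{equation}
M=\int_0^{2\pi}\frac{d\vartheta}{2\pi}\,V^\dagger V,\qquad
\cD=M^{1/2}\cD_0M^{-1/2}.
\end{equation}
Periodicity gives $V^\dagger MV=M$, so $\cD$ is Hermitian. It has the same spectrum as $\cD_0$, and it commutes with $H$ and $N_\sigma$ because $M$ does. From $\partial_\vartheta(V^\dagger V)=iV^\dagger(\cD_0-\cD_0^\dagger)V$ we obtain $M=1+O(L\rho^L)$, and hence $\cD=\cD_{\rm loc}+O(L^2\rho^L)$. We count this remainder as a term with $n=L$. Thus $\cD$ is quasi-local, and for a given $U$ we may take any $\kappa<1$ with
\begin{equation}
\kappa>\tanh\frac{\pi^2}{4\,{\rm arsinh}(U/2J)} .
\end{equation}

For the analyticity in $\eps$, we use the two-constants theorem \cite{Ran} in the following form. Suppose that a function is analytic and bounded by $Ce^{Cn}$ in a disk centered on the real axis, and bounded by $C\kappa^n$ on the real diameter. Then it is bounded by $C\kappa^{n/2}$ in a smaller concentric disk whose radius is independent of $n$. It applies to operators through their matrix elements.

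For real $\theta$, the operators $\cL^{\pm1}$ and $h$ are analytic and bounded in a fixed complex neighborhood of the $\eps$ interval, which we first enlarge slightly. We apply the theorem four times, shrinking the neighborhood each time. Applied to $q_j^{(n+1)}-q_j^{(n)}$, it keeps $\cD_{\rm loc}$ quasi-local. Applied to $\tau(\bar\eps)^\dagger\tau(\eps)-1$, it shows that $\tau^{-1}$ exists and has norm at most $e^{CL}$. It then applies to $\cD_0-\cD_{\rm loc}$, which gives $\|\cD_0\|\le CL$. Finally it applies to $M-1$, with $V^\dagger$ continued as $V(\bar\eps)^\dagger$. Hence $\cD-\cD_{\rm loc}$ stays analytic and exponentially small in $L$. This completes the proof of (i).

For $|\eps|\ll1/L$ we have $\|H/U-\cD\|<1/2$. In that regime, $\cD$ is the integer nearest to $H/U$, namely the Hubbard band index that the strong-coupling expansion \cite{Mac} computes. Statement (i) shows that the series for this operator has a radius of convergence bounded below independently of $L$, and that its sum continues to every $U>0$.

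We obtain (ii) by adiabatic continuation \cite{Has}, with the integer spectrum of $\cD$ taking the place of an energy gap. By Cauchy's estimate, $\cD'=\partial_\eps\cD$ is quasi-local. Let $\cD'_\vartheta=e^{i\vartheta\cD}\cD'e^{-i\vartheta\cD}$. Differentiating $e^{2\pi i\cD}=1$ gives $\int_0^{2\pi}\cD'_\vartheta\,d\vartheta=0$. An integration by parts then shows that
\begin{equation}
A=\int_0^{2\pi}\frac{d\vartheta}{2\pi}\,\vartheta\,\cD'_\vartheta
\quad\text{satisfies}\quad i[\cD,A]=\cD' .
\end{equation}
The solution of $\partial_\eps W=-iAW$ with $W(0)=1$ therefore obeys $W^\dagger\cD W=D$.

We now use the Lieb--Robinson bound for fermions \cite{Nac}. Under evolution for a bounded time with a quasi-local Hermitian generator, an even operator $X$ on $n$ consecutive sites is approximated within distance $m$ of those sites with an error at most $Cne^{-cm}\|X\|$, where $c>0$. Such an evolution therefore preserves quasi-locality, with new constants. It follows that $A$, $W^\dagger AW$ and $W^\dagger HW/U$ are quasi-local, which proves (ii). Since $W$ conserves $N$, the operator $W^\dagger HW$ leaves invariant the space of configurations with only empty and doubly occupied sites. The description of dressed pairs as co-tunneling hard-core bosons is thus exact at every $U>0$, with amplitudes that decay exponentially with range.

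To prove (iii), fix a state and let $g(\eps)=\langle\cD(\eps)\rangle$. In the state rotated by $W^\dagger$, we have $g=\langle D\rangle$ and $g'=i\langle[D,\tilde A]\rangle$, where $\tilde A=W^\dagger AW$. Let $D_I$ be the part of $D$ on the support $I$ of $\tilde A_{j,n}$. Since $D_I^2\le nD_I$,
\[
|\langle[D,\tilde A_{j,n}]\rangle|\le2\|\tilde A_{j,n}\|\sqrt{n\langle D_I\rangle}.
\]
The Schwarz inequality gives $\sum_j\langle D_I\rangle^{1/2}\le(nLg)^{1/2}$, so $|g'|\le C(Lg)^{1/2}$. Hence $\langle\cD\rangle^{1/2}$ and $\langle D\rangle^{1/2}$ differ by at most $C|\eps|L^{1/2}$ in every state. Applying this at times $0$ and $t$, and using the conservation of $\cD$, gives eq.~(\ref{eq:all}).

Finally, we return to the superlattice quench. The conserved pair number can be evaluated in any state with definite occupations $n_{j\sigma}$. The expectation of $q_j$ is that of $h_{aj}$ after an initially maximally mixed carrier has passed the other sites. Conservation of $N_\uparrow$ and $N_\downarrow$ keeps the state of the carrier diagonal, so the phases $e^{-i\theta s_a}$ have no effect on it. The two spin species then evolve independently. At site $j$, the occupation $p_\sigma$ of the carrier becomes $r^2p_\sigma+(1-r^2)n_{j\sigma}$, where $r=\tanh\mu$. Up to terms exponentially small in $L$, the carrier therefore arrives at $j$ with
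\[
p_{j\sigma}=(1-r^2)\sum_{m\ge0}r^{2m}n_{j-1-m,\sigma}.
\]
The hopping term in eq.~(\ref{eq:h}) has zero expectation, and $\langle q_j\rangle=p_{j\uparrow}+p_{j\downarrow}-2p_{j\uparrow}p_{j\downarrow}$. We substitute this into eq.~(\ref{eq:Dloc}) and sum the geometric series. With the same accuracy,
\begin{align}
\langle\cD\rangle&=\sum_j\sum_{m=-\infty}^{\infty}\omega_m\,n_{j\uparrow}n_{j+m,\downarrow},\label{eq:fock}\\
\omega_m&=\int_{-\pi/2}^{\pi/2}\frac{d\theta}{\pi}\,\frac{\tanh^{2|m|}\mu}{\cosh2\mu}.
\end{align}
The two-body problem provides an independent check. At total momentum $\pi-2\theta$, the repulsively bound state has relative wave function proportional to $(-\tanh\mu)^{|m|}$. So $\omega_m$ is exactly the probability that two isolated atoms at distance $m$ are bound. Equation (\ref{eq:fock}) says that these probabilities simply add at any density.

For the state $0,2,0,2,\ldots$, which is the limit of a deep superlattice, only even $m$ contribute. The integrands sum to $\frac12(1+1/\cosh^22\mu)$, and $\cosh^22\mu=1+16\eps^2\sin^2\theta$. The conserved fraction of pairs is therefore
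\begin{equation}
\frac{\langle\cD\rangle}{L/2}=\frac12\left(1+\frac{U}{\sqrt{U^2+16J^2}}\right),
\label{eq:frac}
\end{equation}
up to corrections exponentially small in $L$. For the couplings $U/J=1$, $5$ and $9$ of ref.~\citen{Yam}, this equals $0.62$, $0.89$ and $0.96$.

The bare double occupancy, which is the quantity plotted in ref.~\citen{Yam}, follows at strong coupling. Write $-K=k=k_0+k_++k_-$, where $k_\pm$ changes $D$ by $\pm1$ and $k_0$ conserves it. Put $Z=k_++k_-$, $Y=k_+-k_-$ and $Q=[k_+,k_-]$. By (i) and Cauchy's estimate, the Taylor remainder of $\cD$ is uniform in $L$:
\begin{equation}
\cD=D+\eps Z-\eps^2\bigl(Q+[k_0,Y]\bigr)+O(L\eps^3).
\label{eq:exp}
\end{equation}
The terms that change $D$ are fixed by $[\cD,D+\eps k]=0$. The others are fixed by requiring that the eigenvalues of $\cD$ do not shift in first- and second-order perturbation theory. In the initial state $\langle Q\rangle=2L$, so $\langle\cD\rangle=L/2-2L\eps^2+O(L\eps^3)$, in agreement with eq.~(\ref{eq:frac}).

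We also need a rough bound on the unpaired atoms. A bond term of $k$ or $Y$ has no matrix element between two states in which neither site of the bond is singly occupied. Hence $|\langle k\rangle|$ and $|\langle Y\rangle|$ are at most $C(L\langle S\rangle)^{1/2}$. A bond term of $k_0$ acts only when exactly one of the two sites is singly occupied, so $|\langle k_0\rangle|\le C\langle S\rangle$. Energy conservation, $\langle H\rangle/U=L/2$, reads $\langle S\rangle=2\eps\langle k\rangle$. At all times, therefore, $\langle S\rangle$ and $\langle k_0\rangle$ are $O(L\eps^2)$, and $\langle Y\rangle$ is $O(L\eps)$.

Let a bar denote the expectation averaged over any time window of length at least $1/J$. The equation of motion gives
\[
\bigl|\overline{[H/U,X]}\bigr|\le2\eps\sup_t|\langle X\rangle_t| .
\]
For $X=[k_0,Z]$ we have $[D,X]=[k_0,Y]$, so $\overline{[k_0,Y]}=O(L\eps)$. For $X=Y$ we have $[H/U,Y]=Z+\eps([k_0,Y]-2Q)$, so $\overline Z=2\eps\overline Q+O(L\eps^2)$. The two conserved quantities now read
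\begin{align*}
\langle\cD\rangle&=\overline D+\tfrac12\eps\overline Z+O(L\eps^3),\\
\langle H\rangle/U&=\overline D+\eps\overline Z+O(L\eps^3).
\end{align*}
Eliminating $\overline Z$, we obtain
\begin{equation}
\frac{\overline D}{L/2}=1-\frac{8J^2}{U^2}+O\!\left(\frac{J^3}{U^3}\right).
\label{eq:plat}
\end{equation}
The error is uniform in $L$ and in the position of the window, however late. At $U=9J$ the first two terms give $0.90$, the value seen at short times in ref.~\citen{Yam}. The state is a spin singlet, so the variance of the local spin $S^z_j$ is $\langle s_j\rangle/4$. Averaged over sites and over the window, it equals $2J^2/U^2+O(J^3/U^3)$. The suppression of local moments is thus permanent.

In summary, we have shown that the number of bound pairs in the Hubbard ring is an exact quasi-local U(1) charge for every repulsion. This replaces an approximate conservation law, valid at strong coupling and for a finite time, by an exact one. The key step is that the positivity of $R(z,\bar z)$ bounds the Lax dynamics in a complex strip, which gives exponential locality in operator norm. For the state released from a superlattice, we have obtained the conserved pair fraction in closed form and the strong-coupling plateau of the double occupancy at all times. The proof requires a homogeneous ring, and our bound on the size of the local terms grows rapidly as $U\to0$. It does not cover a harmonic trap, which breaks integrability.

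\end{document}
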